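# Squarefree values of quintic polynomials, and k-free values for k near d/4

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

An integer is *k-free* if it is divisible by no $k$th power of a prime. An irreducible polynomial $f\in\mathbb Z[x]$ of degree $d$ is expected to take $k$-free values with the density predicted by congruences, for every $k\ge2$. Granville [Gra] deduced the squarefree case from the $abc$ conjecture.

The best unconditional results known to us are as follows.

- **The case $k=d-1$** is due to Erdős [Er] and Hooley [Ho1]. At prime arguments, Helfgott [He1] treated polynomials of large entropy and later all cubics [He2]. Reuss [Re] treated all degrees.
- **Large degrees.** After work of Nair [Na] and Heath-Brown [HB2], Browning [Br] reached $k\ge(3d+1)/4$, using work of Salberger [Sa]. For $x^d+c$, Heath-Brown [HB3] reached $k\ge(5d+3)/9$.
- **The case $k=d-2$** was completed in a 2026 preprint of OpenAI [OA]. This includes squarefree values of quartics.
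- **Binary forms.** Greaves [Gre] obtained squarefree values in degree $d\le6$. In general one knows the ranges $d\le2k+2$ (Hooley [Ho2]) and $k>7d/18$ (Xiao [Xi]).

We settle the squarefree problem for quintics and for binary forms of degree seven. We also replace $3/4$ by $1/4+o(1)$, and $7/18$ by $1/8+o(1)$.

Let $\rho(m)$ and $\rho^*(m)$ count the roots of $f$ in $\mathbb Z/m$ and $(\mathbb Z/m)^\times$. Let $C$ be a sufficiently large absolute constant.

**Theorem 1.** *Let $f\in\mathbb Z[x]$ be irreducible over $\mathbb Q$, of degree $d\ge4$, and let $k\ge2$. Suppose that*

$$\text{(a) } d=5,\ k=2,\qquad\text{or (b) } d\le 3k-2,\qquad\text{or (c) } k\ge d/4+C(\log d)^2.$$

*Then, for some $\delta>0$ and every $D>0$,*

$$\#\{1\le n\le X: f(n)\text{ is }k\text{-free}\}=X\prod_p\Big(1-\frac{\rho(p^k)}{p^k}\Big)+O(X^{1-\delta}),$$

$$\#\{q\le X\text{ prime}: f(q)\text{ is }k\text{-free}\}=\pi(X)\prod_p\Big(1-\frac{\rho^*(p^k)}{p^k-p^{k-1}}\Big)+O\Big(\frac X{(\log X)^{D}}\Big).$$

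For example, $n^5+2$ is squarefree for a positive proportion of integers $n$, and for a positive proportion of primes $n$. Parts (a) and (b) cover $k=d-3$ for every $d\ge5$.

**Theorem 2.** *Let $F\in\mathbb Z[U,V]$ be an irreducible form of degree $d\ge7$. Suppose that $d\le4k-1$, or that $k\ge d/8+C(\log d)^2$. Then*

$$\#\{1\le U,V\le X:F(U,V)\text{ is }k\text{-free}\}=X^2\prod_p\Big(1-\frac{\rho_F(p^k)}{p^{2k}}\Big)+o(X^2),$$

*where $\rho_F(m)$ counts the zeros of $F$ in $(\mathbb Z/m)^2$.*

We do not settle the squarefree problem for polynomials of degree six or more.

**Method.** Following [HB3, Re, OA], we turn $p^k\mid f(n)$ into a factorization $n-\theta=\alpha^k\beta$ in a number field. We then use the determinant method [BP, HB1]. Singular reduction is controlled by the random deletion argument of [OA, §3]. There are three new ingredients.

1. We impose congruences on $\alpha$ only, and leave $n$ free.
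2. Unique factorization in an auxiliary ring gives many independent functions on every subvariety, in all dimensions.
3. For quintics, we combine a truncated space of functions with a small archimedean saving.

## 2. Counting with one free coordinate

Let $H$ be large. Let $S$ be a finite set of points $(z,n)\in\mathbb Q^M\times\mathbb Q$ of height $H^{O(1)}$, with distinct values of $z$. Implied constants may depend on fixed parameters, but not on $H$ or $S$.

A *variety* is a closed $\mathbb Q$-irreducible subvariety of $\mathbb A^M\times\mathbb A^1$. It is *bounded* if its degree is $O(1)$ and its primitive Chow form has coefficients $H^{O(1)}$. A polynomial is bounded if it has degree $O(1)$ and integer coefficients $H^{O(1)}$.

We use two standard facts (see [Ph] and [KPS, §2]). The intersection of two bounded varieties has $O(1)$ components, all bounded. The closure of a coordinate projection of a bounded variety is bounded.

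Let $Z_0$ be the closure of the projection of a variety $Z$ to $\mathbb A^M$, and put $r(Z)=\dim Z_0$. Either $Z$ is the *cylinder* $Z_0\times\mathbb A^1$, or $\dim Z=r(Z)$.

Choose $r(Z)$ coordinates $z'$ of $z$ that are algebraically independent on $Z$. Let $t$ run over the other coordinates of $z$, and also over $n$ if $Z$ is not a cylinder. Let $g_t(z',t)$ be the primitive irreducible polynomial vanishing on $Z$, and put
$$\Delta_Z=\prod_t\partial g_t/\partial t.$$
This polynomial does not vanish identically on $Z$, and it is bounded if $Z$ is. A rational point $P\in Z$ with $\Delta_Z(P)\ne0$ is smooth, so its existence forces $Z$ to be geometrically irreducible. A prime $q$ is *good for* $(Z,P)$ if $P$ is $q$-integral and $\Delta_Z(P)$ is a $q$-adic unit.

**Definition.** A bounded variety $Z$ has *threshold* $w$ if the following holds for all small fixed $\varepsilon,\eta>0$. Let $Q\ge H^{w+\varepsilon}$ be a product of $O(1)$ distinct primes in $(H^\eta,2H^\eta]$. Then the points of $S\cap Z$ for which these primes are good, and for which $z$ lies in a given class modulo $Q$, are zeros of a bounded polynomial that does not vanish identically on $Z$. The constants may depend on $Z$ only through its bounds.

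**Proposition 3.** *Let $w_1\ge\dots\ge w_M\ge0$. Suppose that every bounded, geometrically irreducible $Z$ with $r(Z)\ge1$ has threshold $w_{r(Z)}$. Then*
$$|S|\ll_\varepsilon H^{w_1+\dots+w_M+\varepsilon}.$$

*Proof.* Put $\eta=\varepsilon^2$ and $J=\lceil(w_1+1)/\eta\rceil$. All auxiliary primes lie in $(H^\eta,2H^\eta]$.

For each set $\mathcal Q$ of at most $J$ primes, and each class $c$ of $z$ modulo their product, we define recursively a family $\mathcal F(\mathcal Q,c)$ of varieties.

1. Start with the whole space and all members of the families $\mathcal F(\mathcal Q\setminus\{q\},c)$, for $q\in\mathcal Q$.
2. For each geometrically irreducible $Z$ in this list with $r(Z)\ge1$, and each $\mathcal Q'\subseteq\mathcal Q$ with $\eta|\mathcal Q'|\ge w_{r(Z)}+\varepsilon$, take the polynomial given by the definition for $\mathcal Q'$ and $c$. Add the components of its zero set on $Z$.
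3. Close the family under taking components of $Z\cap Z'$ and of $Z\cap\{\Delta_Z=0\}$.

A new member in step 3 has smaller dimension than the members that produce it. Hence each family consists of $O(1)$ bounded varieties.

Let $P\in S$ be integral at $\mathcal Q$. The family belonging to its class has a unique smallest member $Z(\mathcal Q,P)$ containing $P$. This member shrinks as $\mathcal Q$ grows, and its polynomial $\Delta$ is nonzero at $P$.

Fix $P$. Draw distinct primes $q_1,\dots,q_J$ uniformly at random, avoiding the $O(1)$ primes in the denominators of $P$. Put
$$\mathcal Q_j=\{q_1,\dots,q_j\},\qquad Z_j=Z(\mathcal Q_j,P),\qquad r_j=r(Z_j).$$
Let $\pi_j$ be the probability that $Z_j\ne Z_{j-1}$. Each change lowers the dimension, so $\sum\pi_j\le M+1$.

Call $i\le j$ *exceptional at time $j$* if $Z'=Z(\mathcal Q_j\setminus\{q_i\},P)$ differs from $Z_j$, or if $q_i$ is not good for $(Z',P)$. By symmetry the first event has probability $\pi_j$. The second has probability $o(1)$, since the other primes determine $Z'$ and only $O(1)$ auxiliary primes divide $\Delta_{Z'}(P)$. By Markov's inequality, there are more than $1/\varepsilon$ exceptional indices with probability at most $\varepsilon J\pi_j+o(1)$.

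Call $j$ *late* if $r_j\ge1$ and $j\eta\ge w_{r_j}+2\varepsilon$. At a late time there must be more than $1/\varepsilon$ exceptional indices. Otherwise step 2, applied to $Z_j$ and the non-exceptional primes, would give a smaller member containing $P$.

So the expected number of late times is $O(\varepsilon J)$, and with probability at least $1/2$ their number is $O(\varepsilon/\eta)$. These constants are independent of $\varepsilon$. In that event, for small $\varepsilon$,
$$r_J=0,\qquad \eta\sum_{j<J}r_j=\sum_{r=1}^M\eta\,\#\{j<J:r_j\ge r\}\le\sum_rw_r+O(\varepsilon).\tag{1}$$

By averaging, one sequence of primes gives (1) for at least a third of $S$. Fix it, and fix one of the $O(1)$ possible sequences $(r_j)$. Given $z$ modulo $q_1\cdots q_j$, there are $O(1)$ choices of $Z_j$. There are then $O(q_{j+1}^{r_j})$ choices of $z$ modulo $q_{j+1}$, because the reduction of $(Z_j)_0$ has bounded degree and dimension at most $r_j$. At time $J$ there are $O(1)$ choices of $z$ itself. The result follows from (1). ∎

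## 3. Arithmetic reduction

In Theorem 1 put $F(U,V)=V^df(U/V)$, and in Theorem 2 put $f(x)=F(x,1)$. We call these the *polynomial case* and the *form case*.

**Proposition 4.** *There is $\delta\in(0,1)$ with the following properties.*

1. *In the polynomial case, $O(X^{1-\delta})$ primes $p$ satisfy $p^k\mid f(n)$ for some $1\le n\le X$.*
2. *In the form case, $O(X^{2-\delta})$ primes $p$ satisfy $p^k\mid F(U,V)$ for some coprime $1\le U,V\le X$.*

*Deduction of Theorem 1.* Detect $k$-freeness by $\sum_{m^k\mid f(n)}\mu(m)$, and put $Y=X^{1/3}$. We have $\rho(m^k)\ll m^\varepsilon$ for squarefree $m$. A squarefree $m>Y$ has a prime factor above $Y$ or a divisor in $(Y,Y^2]$. By Proposition 4 and the divisor bound, the terms $m>Y$ contribute
$$\ll X^\varepsilon(X/Y+Y^2+X^{1-\delta}).$$
For integer arguments, the terms $m\le Y$ give the main term with a power saving. For prime arguments, apply the Siegel–Walfisz theorem to $m\le(\log X)^{2D}$. Bound the remaining $m\le Y$ by counting all integers. ∎

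*Deduction of Theorem 2.* For large $p$, the coprime solutions of $p^k\mid F(U,V)$ lie in at most $d$ lattices of index $p^k$. Two such points in the same lattice make an angle $\gg p^k/X^2$, so there are $O(X^2/p^k+1)$ of them. Thus $O(X^2/Y+X^{2-\delta})$ coprime pairs have $p^k\mid F(U,V)$ for some $p>Y$.

Summing over $\gcd(U,V)$ gives the same bound for all pairs, since pairs with a common prime factor above $Y$ number $O(X^2/Y)$. Apply the Chinese remainder theorem to the primes $p\le Y$, and let $Y\to\infty$ slowly. ∎

The rest of the paper proves Proposition 4. We may assume $p>X^{0.99}$. In the polynomial case we may also assume $X/2<n\le X$, and we put $(U,V)=(n,1)$. For each $p$ choose one pair $(U,V)$, and write $n=U/V$.

Let $\theta$ be a root of $f$ and $K=\mathbb Q(\theta)$. Exactly one prime $\mathfrak p$ above $p$ divides $U-\theta V$. It has norm $p$, and $\mathfrak p^k$ divides $U-\theta V$. By finiteness of the class group and the unit theorem, there is $\alpha\in\mathcal O_K$ with $(\alpha)=\mathfrak p\mathfrak a$, where $\mathfrak a$ lies in a fixed finite set and all conjugates satisfy $|\alpha_i|\asymp p^{1/d}$. Define $\beta_i$ by
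$$\alpha_i^k\beta_i=n-\theta_i\qquad(1\le i\le d).\tag{2}$$
The numbers $V\beta_i$ have bounded denominators. For $i\ne j$, no prime above $p$ divides both $\alpha_i$ and $\alpha_j$. Hence *the ratio $\alpha_i/\alpha_j$ determines $p$.*

**Polynomial case.** Let $z\in\mathbb Z^d$ be the coordinates of $\alpha$ in an integral basis. After a dyadic subdivision, $|\alpha_i|\asymp A$ and $|\beta_i|\asymp B=X/A^k\gg1$. Put $H=X^{1+\varepsilon}$. We can choose $(a,b)$ from a fixed finite set so that
$$a,b>0,\qquad ka+b=1,\qquad A\le H^a,\qquad B\le H^b.$$
Note that $ab\le1/(4k)$.

**Form case.** Split the primes according to a nonzero coordinate of $\alpha$. Let $z\in\mathbb Q^{d-1}$ consist of the other coordinates divided by that one. Put $H=X$.

In both cases $S$ is the set of points $(z,n)$, one for each $p$.

If some $\alpha_i$ vanishes identically on $Z$, or if $n$ or some $\alpha_i/\alpha_j$ is constant on $Z$, then $|S\cap Z|=O(1)$. Such a $Z$ has threshold $0$. **From now on $Z$ is bounded, geometrically irreducible and of none of these kinds, and $r=r(Z)\ge1$.** The Galois group of $\overline{\mathbb Q}/\mathbb Q$ acts on $\overline{\mathbb Q}(Z)$, fixing $n$ and permuting the indices $i$ transitively.

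## 4. Monomials and determinants

### 4.1 Independent monomials

For nonempty $I\subseteq\{1,\dots,d\}$, let $R_I$ be the $\overline{\mathbb Q}$-algebra generated by $n$ and $\alpha_i,\beta_i$ $(i\in I)$, subject to (2). It is spanned by the *basic monomials*
$$n^l\prod_{i\in I}\alpha_i^{e_i}\beta_i^{v_i},\qquad\text{where } e_i<k\text{ or }v_i=0\text{ for each }i.$$
In $\overline{\mathbb Q}[n,\alpha_i^{\pm1}]$, such a monomial is $\alpha^u$ times a monic polynomial in $n$ of degree $y$. Here $u=e-kv$ and $y=l+\sum v_i$.

The pair $\gamma=(u,y)$ determines the monomial, which we call $m_\gamma$. So the $m_\gamma$ form a basis, and $R_I$ embeds in the Laurent ring. The exponents form the semigroup
$$\Gamma_I=\Big\{(u,y): y\ge\sum_i\lceil\max(-u_i,0)/k\rceil\Big\}.$$
It is generated by the exponents $\mathsf A_i,\mathsf B_i$ of $\alpha_i,\beta_i$. One checks that
$$\Gamma_I\setminus(\mathsf A_i+\Gamma_I)=\{l=e_i=0\},\qquad \Gamma_I\setminus(\mathsf B_i+\Gamma_I)=\{l=v_i=0\}.\tag{3}$$
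Put $\sigma=\sum u_i$ and $x=\sigma+ky\ge0$. Thus $(x,y)$ is the bidegree in $(\alpha,\beta)$. We omit the subscript $I$ when it is the full set.

The next lemma is stated in the polynomial case. In the form case we apply it to the cone over $Z$ in the variables $\alpha$, which replaces $r$ by $r+1$.

**Lemma 5.**

1. *If $Z$ is not a cylinder, there are $I$ with $|I|=r$ and $i\in I$ such that the $m_\gamma$ with $\gamma\in\Gamma_I\setminus(\mathsf B_i+\Gamma_I)$ are linearly independent on $Z$.*
2. *If $Z$ is a cylinder and $r<d$, the same holds with $|I|=r+1$ and $\mathsf A_i$ in place of $\mathsf B_i$. If $Z_0$ is not affine-linear, we may use some $\mathsf A_i+\mathsf A_j$ in place of $\mathsf A_i$.*

*Proof.* Each $\alpha_i$ is prime in $R_I$, because $R_I/(\alpha_i)=\overline{\mathbb Q}[\beta_i,\alpha_j^{\pm1}:j\ne i]$. Inverting these primes gives the Laurent ring. By Nagata's criterion, $R_I$ is a unique factorization domain.

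In case 1 choose $I$ to index a transcendence basis among the $\alpha_i$. In case 2 add one more index, chosen to give a nonlinear relation if $Z_0$ is not affine-linear. The kernel of $R_I\to\overline{\mathbb Q}(Z)$ has height one, so it is generated by one element $G$. In case 1, $G$ has positive degree in $n$. In case 2, it is the irreducible relation among the $\alpha_i$, $i\in I$.

Order the exponents by $y$, then by $\sigma$, then lexicographically. Let $\gamma_0$ be the leading exponent of $G$. Every nonzero multiple of $G$ has leading exponent in $\gamma_0+\Gamma_I$. So the monomials outside that set are independent on $Z$. Finally, $\gamma_0$ lies in $\mathsf B_i+\Gamma_I$, in $\mathsf A_i+\Gamma_I$, or in $\mathsf A_i+\mathsf A_j+\Gamma_I$, in the respective cases. ∎

For generators $\mathsf G,\mathsf G'$, the complement of $\mathsf G+\mathsf G'+\Gamma_I$ is the disjoint union of the complement of $\mathsf G+\Gamma_I$ and a translate of the complement of $\mathsf G'+\Gamma_I$. Their counts therefore add.

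**Lemma 6.** *Let $\Lambda\subseteq K=\mathbb Q^d$ be a subspace of dimension $m$ on which any $m$ of the $\alpha_i$ are linearly independent. Fix $x,y$ larger than a suitable constant. On $\Lambda$, the functions $\alpha^u$ with $(u,y)\in\Gamma$ of bidegree $(x,y)$ span a space of dimension at least*
$$x+(d-1)ky-O(1)\quad\text{if }m=2,$$
$$\tfrac12x^2+8xy+12y^2-O(x+y)\quad\text{if }(m,d,k)=(3,5,2).$$

*Proof.* These functions include all products of a monomial of degree $x-dk$ in the $\alpha_i$ and one of degree $ky-dk$ in the $\alpha_i^{-1}$. So the dimension is at least the bigraded Hilbert function of the graph of $[\alpha_i]\mapsto[\alpha_i^{-1}]$ on $\mathbb P(\Lambda)$.

For $m=2$ this map is given by forms of degree $d-1$ without common zero. For $m=3$ it is given by quartics with ten simple base points. The multidegrees of the graph are therefore $(1,d-1)$ and $(1,4,6)$. These give the stated leading terms. The errors are uniform because the graphs have bounded degree. ∎

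We also need a lattice count. Suppose $|I|=m+1$ and $x,y=O(T)$. The number of $\gamma\in\Gamma_I$ of bidegree $(x,y)$ is
$$\frac1{m!}\sum_{i=0}^m\binom mi^2x^i(ky)^{m-i}+O(T^{m-1}).\tag{4}$$
Indeed, up to a boundary error, the $u$ are the lattice points of $x\Sigma-ky\Sigma$, where $\Sigma$ is the standard $m$-simplex. The main term is the classical formula for the volume of this difference of simplices.

### 4.2 The determinant

In the polynomial case, give $m_\gamma$ the *weight* $\mathrm{wt}=ax+by$. Its values on $S$, and their conjugates, are $\ll H^{\mathrm{wt}}$.

In the form case, we use only monomials with $\sigma=0$ and $y\le T$, and we multiply their values by $V^T$. We give them all weight $T$, and the same bound holds. In both cases the values have denominators $O_T(1)$.

**Lemma 7.** *Suppose that, as $T\to\infty$, there are $N\sim\nu T^{\dim Z}$ basic monomials that are independent on $Z$. Suppose they have exponents $O(T)$, have $y\le y_0T$, and have mean weight at most $(h+o(1))T$, uniformly in $Z$. Then $Z$ has threshold $h/s$, where*
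$$s=\frac r{r+1}(r!\,\nu/y_0)^{1/r}\ \text{ for a cylinder},\qquad s=\frac r{r+1}(r!\,\nu)^{1/r}\ \text{ otherwise.}\tag{5}$$

*Proof.* Take a class of points as in the definition of threshold. If $Z$ is not a cylinder, then $n$ modulo each $q\mid Q$ is a simple root of $g_n(z',\cdot)$. We can therefore split into $O(1)$ classes on which $n$ is also fixed modulo $Q$, and multiply the resulting polynomials.

Form the determinant of the $N$ monomials at any $N$ points of the class. Let $q\mid Q$. The $\alpha_i$ are units at $q$. By Hensel's lemma, each monomial is a $q$-integral power series in $r$ local parameters $\zeta$, whose values are divisible by $q$. For a cylinder, the coefficients are polynomials in $n$ of degree at most $y_0T$.

Expand the determinant by columns. A nonzero term uses $N$ distinct monomials $\zeta^j$, or $n^l\zeta^j$ for a cylinder. The least possible value of $\sum|j|$ is $(s+o(1))NT$. Apart from a bounded denominator, the determinant is thus divisible by $Q^{(s-o(1))NT}$. Its conjugates are $\ll H^{(h+o(1))NT}$.

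If $Q\ge H^{h/s+\varepsilon}$ and $T$ is a large constant, the determinant vanishes. So the evaluation matrix has rank less than $N$. Its minors give a nontrivial linear relation of height $H^{O(1)}$. Clear the powers of the $\alpha_i$ from the denominators, and expand the coefficients in a $\mathbb Q$-basis of the splitting field. One of the resulting polynomials is as required. ∎

## 5. Polynomials of general degree

Say that $Z$ has *volume at least $W$* if the monomials of weight at most $T$ span on $Z$ a space of dimension at least $(W-o(1))T^m/m!$, where $m=\dim Z$. Choosing monomials in order of weight gives $h=m/(m+1)$ and $y_0=1/b$. By Lemma 7, $Z$ then has threshold
$$\kappa_r(bW)^{-1/r}\ \text{ for a cylinder},\qquad W^{-1/r}\ \text{ otherwise},\qquad \kappa_r=\frac{(r+1)^{2+1/r}}{r(r+2)}.$$

For one index $i$, the number of allowed pairs $(e_i,v_i)$ of weight at most $T$ is asymptotic to $(1/a+k/b)T=T/(ab)$. Hence $\Gamma_I$ and the two sets in (3) give the volumes
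$$(ab)^{-|I|},\qquad a(ab)^{-|I|},\qquad b(ab)^{-|I|}.$$
Lemma 5 now gives the following thresholds.

**Table 1.**

| $Z$ | threshold |
|---|---|
| not a cylinder | $ab^{1-1/r}$ |
| cylinder, $r<d$ | $\kappa_r\,ab$ |
| cylinder, $Z_0$ not affine-linear | $2^{-1/r}\kappa_r\,ab$ |
| whole space | $\kappa_d\,ab^{1-1/d}$ |

**Lemma 8.** *If $r=1$, then $Z$ has threshold $1/(2k)$.*

*Proof.* A cylinder over a nonlinear curve has threshold $\kappa_1ab/2\le1/(3k)$.

Suppose $Z$ is a cylinder over a line. The ratios $\alpha_i/\alpha_j$ are nonconstant, so the line spans a plane $\Lambda$ to which Lemma 6 applies. For each $y\le T/b$, take $x=\lfloor(T-by)/a\rfloor$. Monomials with different $y$ have different degrees in $n$, so the dimensions add. This gives
$$bW\ge\frac1a+\frac{(d-1)k}b\ge k\big(1+\sqrt{d-1}\big)^2>7k,\tag{6}$$
by Cauchy's inequality. As $\kappa_1=8/3$, this suffices.

Now let $Z$ be a curve. Let $\delta_\alpha$ and $\delta_\beta$ be the degrees on $Z$ of generic linear forms in the $\alpha_i$ and in the $\beta_i$. If a function $\psi$ has degree $D$, then the function field has a basis over $\overline{\mathbb Q}(\psi)$ consisting of $D$ monomials of bounded degree. Multiplying these by powers of $\psi$ shows that
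$$W\ge\max(\delta_\alpha/a,\ \delta_\beta/b,\ \deg n).\tag{7}$$
So $W\ge2k$ unless $\delta_\alpha=1$ and $b<1/2$.

In that case the function field is $\overline{\mathbb Q}(t)$, with $\alpha_i=c_i(t-t_i)$ and the $t_i$ distinct. Write $n=g_1/g_2$ in lowest terms, and let $o_i$ be the order of $g_1-\theta_ig_2$ at $t_i$. The Wronskian $g_1'g_2-g_1g_2'$ gives
$$\sum(o_i-1)\le\deg g_1+\deg g_2-1.$$
Counting finite poles of the $\beta_i$ gives $\delta_\beta\ge\deg g_2+\sum(k-o_i)_+$. Therefore
$$\deg n+\delta_\beta\ge d(k-1)+1\ge3k-1.$$
So $\deg n\ge2k$ or $\delta_\beta\ge k$, and again $W\ge2k$. ∎

*Proof of Proposition 4 in cases (b) and (c).* Put
$$\mu_r=4\max_{0\le\lambda\le1}\lambda(1-\lambda)^{t}=\frac{4t^t}{(1+t)^{1+t}},\qquad t=1-\frac1r.$$
Both $\kappa_r$ and $\mu_r$ decrease with $r$. Logarithmic differentiation in $t$ gives $\mu_r\le3^{1/r}\le\kappa_r$ for $r\ge2$. By Table 1 and Lemma 8, Proposition 3 applies with
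$$4kw_1=2,\qquad 4kw_r=\max(\kappa_r,\kappa_d\mu_d)\quad(r\ge2).$$
Hence
$$|S|\ll H^{E_d/(4k)+\varepsilon},\qquad E_d=2+\sum_{r=2}^d\max(\kappa_r,\kappa_d\mu_d).$$
Since $\kappa_r\mu_r=1+O(r^{-1}\log r)$, we have $E_d=d+O(\log^2d)$. This proves case (c).

For (b), direct evaluation gives
$$E_4<7.73,\qquad E_7<11.76,\qquad E_{10}<15.60.$$
Also $E_{d}-E_{d-1}\le\kappa_d\mu_d$. For $d\ge4,\ 7,\ 11,\ 12$ respectively, this is less than $1.89,\ 1.52,\ 1.35,\ 4/3$. It follows that $E_d<4k$ whenever $4\le d\le3k-2$. ∎

## 6. Quintics

Let $d=5$ and $k=2$. Put $\lambda=2a=1-b$. Since $p>X^{0.99}$, we have $0.39\le\lambda<1$. Set
$$w=0.1853,\qquad\omega=0.0182.$$
Divide $S$ into $O(H^{4\omega})$ parts, on each of which the direction $z/|z|$ varies by $O(H^{-\omega})$. We show that, for each part, every $Z$ has threshold $w$. Proposition 3 then gives
$$|S|\ll H^{4\omega+5w+\varepsilon}=H^{0.9993+\varepsilon},$$
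which proves case (a).

Fix a Galois automorphism $\iota$ that permutes the indices as a 5-cycle. Any $\iota$-invariant equivalence relation on the indices has one class or five.

### 6.1 Varieties that are not cylinders

For $r\ge3$, Table 1 gives threshold $ab^{2/3}<0.163$.

**Curves.** We show that $W\ge5.8>1/w$, in the notation of Lemma 8. If $\delta_\alpha\ge3$, or if $\delta_\alpha,\delta_\beta\ge2$, then (7) gives $W\ge6$.

Suppose $\delta_\alpha=1$. If some $\beta_i$ has a finite pole, then the positive powers of $\alpha_1$ and of $\beta_i$ are jointly independent. So $W\ge1/a+1/b\ge(1+\sqrt2)^2>5.8$. Otherwise $n$ is a polynomial in $t$ with five critical points $t_i$, and $W\ge\deg n\ge6$.

It remains to exclude $\delta_\alpha=2$ with $\delta_\beta\le1$. In this case $\deg n\le5$, by (2).

If $\delta_\beta=0$, the function field contains all five roots $\sqrt{n-\theta_i}$. This forces $\deg n\ge32$, a contradiction.

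If $\delta_\beta=1$, the curve is rational. The automorphism $\iota^2$ fixes each of the at most two poles of the $\alpha_i$, so every $\alpha_i$ has degree two. It also fixes the unique pole of the $\beta_i$. No $\alpha_i$ vanishes at that pole, for otherwise all would, and so would every $n-\theta_i$. By (2), the zeros of the $\alpha_i$ then contribute at least $10$ to the ramification of $n$. This exceeds $2\deg n-2$, contradicting the Riemann–Hurwitz formula.

**Surfaces.** We show that $W\ge32>1/w^2$.

By Galois symmetry, every $\alpha_i$ is transcendental over $\overline{\mathbb Q}(n)$. Algebraic dependence is an $\iota$-invariant equivalence relation on the $\alpha_i$, so any two of them are independent. Thus each pair $I=\{i,j\}$ has a generator $G_{ij}$ as in Lemma 5, and $W\ge1/(a^2b)$. This is at least $32$ when $b\ge1/2$, so assume $b<1/2$.

Suppose some $G_{ij}$ is not affine-linear in $\alpha_i,\alpha_j,\beta_i,\beta_j$. Repeat the proof of Lemma 5, ordering first by $x+y$. The leading exponent is a sum of at least two generators, so
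$$W\ge\frac{2\min(a,b)}{(ab)^2}\ge32.$$

Otherwise all ten pairs satisfy relations
$$c_{ij}\beta_i+c_{ji}\beta_j=\ell_{ij}(\alpha_i,\alpha_j),\qquad(c_{ij},c_{ji})\ne(0,0),$$
with $\ell_{ij}$ affine-linear. At least ten of the $c_{ij}$ are nonzero, so we may relabel to get $c_{12}c_{13}\ne0$.

View $\overline{\mathbb Q}(Z)$ as a function field in one variable over $\overline{\mathbb Q}(n)$. All the $\alpha_i$ have the same degree $D$ in it. Take a place $v$ with $v(\alpha_1)>0$, and note that $v(\beta_i)=-2v(\alpha_i)$. In each relation the least valuation must occur twice. So for each $j\in\{2,3\}$ one of the following holds:

- (i) $v(\alpha_j)=-2v(\alpha_1)\le-2$;
- (ii) $v(\alpha_j)=v(\alpha_1)$, and $\beta_j/\beta_1$ reduces to a nonzero element of $\overline{\mathbb Q}$. The residue field then contains $\sqrt{(n-\theta_1)/(n-\theta_j)}$.

If (ii) holds for both $j$, then $v$ has degree at least four. If (i) holds for one and (ii) for the other, then some $\alpha_j$ has a pole of order at least two at a place of degree at least two. If (i) holds for both, apply the power of $\iota$ that sends $2$ to $3$. It moves $v$, because the $v(\alpha_i)$ are not all equal. So $\alpha_3$ has two distinct poles of order at least two.

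In every case $D\ge4$. Multiply a basis of the function field over $\overline{\mathbb Q}(\alpha_1,\beta_1)$ by the monomials in $\alpha_1,\beta_1$. This gives $W\ge D/(ab)\ge32$.

### 6.2 Cylinders

For $r=1$, Table 1 and (6) give threshold $1/6$. For nonlinear $Z_0$ with $r=2$ or $3$, Table 1 gives threshold $2^{-1/r}\kappa_r/8<0.173$. It remains to treat planes, affine 3-spaces, hypersurfaces and the whole space.

On a three-dimensional rational subspace, any three $\alpha_i$ are independent. Indeed, no two are proportional, by symmetry. Every triple in $\mathbb Z/5$ is an arithmetic progression, so the translates of one dependent triple would force all five forms into a span of dimension two. Thus Lemma 6 applies to every such subspace.

Write $\xi=x/(2T)$ and $\eta=y/T$. Call $\Pi(\xi,\eta)$ a *density* for $Z$ if some set of basic monomials, independent on $Z$, contains at least $(\Pi(\xi,\eta)-o(1))T^r$ members with $y=\eta T$ and $x\le2\xi T$, for all $\xi,\eta>0$. Put
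$$\varphi=\xi^4+16\xi^3\eta+36\xi^2\eta^2+16\xi\eta^3+\eta^4.$$
The densities in Table 2 arise as follows.

1. For a plane through $0$, sum the bound of Lemma 6 with $m=2$ over $x$.
2. For a plane not through $0$, apply Lemma 6 to its three-dimensional span. Homogeneous functions of one degree that are independent on the span remain independent on the plane.
3. For an affine 3-space, apply Lemma 6 to its space of directions and sum over $x$. Independence follows by taking leading homogeneous parts.
4. For a hypersurface, use $\Gamma\setminus(\mathsf A_i+\Gamma)$. Translation by $\mathsf A_i$ raises $x$ by one, so the cumulative count is given by (4).
5. For the whole space, sum (4) over $x$.

In the first three cases we choose independent functions $\alpha^u$ for each $y$, in increasing order of $x$. Different values of $y$ are separated by the degree in $n$.

Now restrict to the region
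$$0\le\eta\le1,\qquad0\le\xi\le\xi_*(\eta)=c(1-\eta)+\eta/2.$$
Take $c=1.4$ in cases 1–4, and $c=1.24$ in case 5. Then Lemma 7 applies with $y_0=1$ and $h=\lambda\bar\xi+(1-\lambda)\bar\eta$, where
$$\nu=\int_0^1\Pi(\xi_*,\eta)\,d\eta,\qquad \nu\bar\eta=\int_0^1\eta\,\Pi(\xi_*,\eta)\,d\eta,$$
$$\nu\bar\xi=\int_0^1\Big(\xi_*\Pi(\xi_*,\eta)-\int_0^{\xi_*}\Pi\,d\xi\Big)d\eta.$$

**Extra divisibility in cases 1 and 5.** Here $Z_0$ is a vector space. Use coordinates from a basis of $Z_0\cap\mathbb Z^5$. For $q\mid Q$, some coordinate $\psi$ is a $q$-adic unit on the class. Take as local parameters $\psi-\psi_0$ and the increments $\zeta$ of the $r-1$ ratios of the other coordinates to $\psi$.

A monomial equals $\psi^\sigma$ times a series in $\zeta$ times a polynomial in $n$. Multiply each row by the unit $\psi^{2T}$. Since $\sigma\ge-2T$, the terms $n^l(\psi-\psi_0)^i\zeta^j$ that occur satisfy
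$$0\le i\le TL(l/T),\qquad L(\eta)=2(\xi_*(\eta)-\eta+1)=2c+2-(2c+1)\eta.$$
For $N$ distinct triples $(l,i,j)$ and any $t>0$,
$$\sum(i+|j|)\ge NtT-\sum_{\text{all allowed }(l,i,j)}(tT-i-|j|)_+ .$$
The last sum is asymptotic to
$$\frac{T^{r+2}}{(r+1)!}\int_0^1\big(t^{r+1}-(t-L(\eta))_+^{r+1}\big)\,d\eta.$$
Hence, for $1\le t\le2c+2$, we may replace (5) by
$$s=t-\frac1{(r+1)!\,\nu}\Big(t^{r+1}-\frac{(t-1)^{r+2}}{(r+2)(2c+1)}\Big).\tag{8}$$
We use (8) with $t=4.5$ in case 1 and $t=3.55$ in case 5. In the other cases we use (5).

The integrals are rational numbers. They are evaluated by
$$\int_0^1\xi_*^i\eta^j\,d\eta=\frac{i!\,j!}{(i+j+1)!}\sum_{l=0}^i\binom{j+l}lc^{i-l}2^{-l}.$$

**Table 2.** Each entry is correct to within one unit in its last place.

| case | $r$ | $\Pi$ | $\nu$ | $\bar\xi$ | $\bar\eta$ | $s$ |
|---|---|---|---|---|---|---|
| 1 | 2 | $2\xi^2+16\xi\eta$ | 8.34000 | 0.49636 | 0.54576 | 2.8762 |
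| 2 | 2 | $2\xi^2+16\xi\eta+12\eta^2$ | 12.34000 | 0.33547 | 0.61197 | 3.3119 |
| 3 | 3 | $\frac43\xi^3+16\xi^2\eta+24\xi\eta^2$ | 12.67967 | 0.53217 | 0.58852 | 3.1780 |
| 4 | 4 | $\frac23\varphi$ | 10.52228 | 0.59062 | 0.59011 | 3.1891 |
| 5 | 5 | $\frac43\int_0^\xi\varphi\,d\xi$ | 4.62516 | 0.59425 | 0.59590 | 2.9576 |

For $0.39\le\lambda\le1$, the values of $h$ in cases 1–4 are less than
$$0.527,\qquad0.505,\qquad0.567,\qquad0.5907.$$
The corresponding values of $ws$ exceed
$$0.532,\qquad0.613,\qquad0.588,\qquad0.5909.$$
So these cases have threshold $w$. In case 5 we have only
$$h<0.5953,\qquad ws>0.5480,\tag{9}$$
and we need a further saving.

### 6.3 The archimedean saving

In case 5 we use all basic monomials in the region. This set is symmetric in the indices, so all conjugates of the determinant have the same absolute value.

On our part of $S$ we have $\alpha_i/\alpha_1=c_i(1+\zeta_i)$ for $2\le i\le5$. Here the $c_i$ are fixed, $|c_i|\asymp1$, and $\zeta_i\ll H^{-\omega}$. So $m_\gamma$ has a convergent expansion in terms $\alpha_1^\sigma n^l\zeta^j$ with $0\le l\le y$. Since $A^\sigma X^y=A^xB^y$, such a term is
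$$\ll H^{\mathrm{wt}(\gamma)}X^{-(y-l)}H^{-\omega|j|}.$$
We may truncate the expansions at a large constant order, with negligible error.

Put $\tau(\sigma,l)=2.75\,(\sigma/2+2l)_+$. Since $X\ge H^{5.5\omega}$,
$$X^{-(y-l)}\le H^{-\omega(\tau(\sigma,y)-\tau(\sigma,l))}.$$
A nonzero term in the column expansion of the determinant uses distinct triples $(\sigma,l,j)$. Hence the determinant is $\ll H^{\sum\mathrm{wt}(\gamma)-\omega\Theta}$, where
$$\Theta=\sum_\gamma\tau(\sigma,y)-\sum_{\sigma,l,j}\big(\tau(\sigma,l)-|j|\big)_+ .$$
The second sum runs over $0\le l\le T$, over $\sigma\le2T\xi_*(l/T)-2l$, and over $j\in\mathbb Z_{\ge0}^4$.

We have $\tau(\sigma,y)=2.75\,T(\xi+\eta)$ and $\sum_j(\tau-|j|)_+=\tau^5/120+O(T^4)$. So $\Theta=(g+o(1))NT$, where
$$g=2.75(\bar\xi+\bar\eta)-\frac{2.75^5}{360\,\nu}\int_0^1(1.24+0.26\eta)^6\,d\eta=3.2728\ldots-0.6528\ldots>2.61.$$
In the proof of Lemma 7 we may therefore replace $h$ by $h-\omega g$. By (9),
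$$h-\omega g<0.5953-0.0475=0.5478<ws.$$
The whole space has threshold $w$, and Theorem 1 is proved. ∎

## 7. Binary forms

In the form case $M=d-1$ and $h=y_0=1$.

Let $|I|=m+1$. By (4), the number of $u$ that occur with $\sigma=0$ and $y\le T$ is asymptotic to $\binom{2m}m(kT)^m/m!$. Up to a boundary error, they fill a centrally symmetric polytope.

In each set in (3), $u$ determines $y$. The first set consists of those $u$ for which $u_i$ is a nonpositive multiple of $k$, a proportion $1/(2k)$. The second consists of those with $u_i\ge0$, a proportion $1/2$. For the whole space, we sum (4) with $x=ky$ over $y\le T$.

Apply Lemma 5 to the cone over $Z$, and then Lemma 7. We find that $Z$ has threshold $k^{-1}(1+1/r)\,C_Z^{-1/r}$, where
$$C_Z=\begin{cases}\binom{2r-1}r&\text{if }Z\text{ is not a cylinder},\\[2pt] \frac1{r+1}\binom{2r+1}r&\text{if }Z\text{ is a proper cylinder},\\[2pt] \frac1{r+1}\binom{2r}r&\text{if }Z\text{ is the whole space}.\end{cases}\tag{10}$$
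For a cylinder with $Z_0$ not affine-linear, $C_Z$ may be doubled.

**Lemma 9.** *If $r=1$, then $Z$ has threshold $2/(2k+1)$.*

*Proof.* A cylinder over a nonlinear curve has threshold $2/(3k)$. For a cylinder over a line, Lemma 6 with $x=ky$ gives $\nu=dk/2$, and so threshold $4/(dk)$. Both suffice.

Let $Z$ be a curve, and let $\delta_\alpha,\delta_\beta$ now be the degrees of the projective maps $[\alpha_i]$ and $[\beta_i]$. By (2), together they map $Z$ birationally onto its image. Forms of bidegree $(kT,T)$ therefore give $\nu=k\delta_\alpha+\delta_\beta$, and the threshold is $2/\nu$. We must show that $\nu>2k$.

If $\delta_\alpha\ge2$, this can fail only when $(\delta_\alpha,\delta_\beta)=(2,0)$. Then each $(n-\theta_i)/(n-\theta_1)$ is a constant times $(\alpha_i/\alpha_1)^k$, so $\deg n\le2k$. But Kummer theory gives $\deg n\ge k^{d-1}$, a contradiction.

If $\delta_\alpha=1$, write $[\alpha_i]=[c_i(t-t_i)]$ with the $t_i$ distinct, and define $o_i$ as in Lemma 8. Clearing denominators in $(g_1-\theta_ig_2)/(t-t_i)^k$ gives
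$$\delta_\beta=\deg n-k+\sum(k-o_i)_+.$$
The Riemann–Hurwitz formula gives $\sum(o_i-1)\le2\deg n-2$. Hence $\nu\ge1+d(k-1)/2>2k$, since $d\ge7$. ∎

*Proof of Proposition 4 in the form case.* Put
$$\chi_r=\Big(1+\frac1r\Big)\Big(\frac1{r+1}\binom{2r}r\Big)^{-1/r}.$$
All three cases of (10) give threshold $\chi_r/k$ or better. The Catalan numbers are log-convex, so $\chi_r$ decreases. Stirling's formula gives $\chi_r=1/4+O(r^{-1}\log 2r)$. Proposition 3 therefore gives
$$|S|\ll X^{(d/4+O(\log^2d))/k+\varepsilon}.$$
This suffices when $k\ge d/8+C(\log d)^2$.

For $d\ge7$, (10) also allows the choice
$$(kw_2,\dots,kw_6)=(0.867,\ 0.648,\ 0.558,\ 0.518,\ 0.518),\qquad kw_r=\chi_r\quad(r\ge7).$$

If $k=2$ and $d=7$, Lemma 9 allows $kw_1=0.867$. Then $\sum w_r=1.988<2$.

If $k\ge3$, take $kw_1=1$. The numbers $\chi_7,\dots,\chi_{10}$ are less than $0.481,\ 0.454,\ 0.433,\ 0.416$. So $k\sum w_r<5.9$ for $d\le11$. Each further degree adds less than $1/2$. Hence $k\sum w_r<2k$ whenever $d\le4k-1$.

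This completes the proofs of Proposition 4 and Theorem 2. ∎

## References

[BP] E. Bombieri and J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. 59 (1989).

[Br] T. D. Browning, *Power-free values of polynomials*, Arch. Math. 96 (2011).

[Er] P. Erdős, *Arithmetical properties of polynomials*, J. London Math. Soc. 28 (1953).

[Gra] A. Granville, *ABC allows us to count squarefrees*, IMRN (1998).

[Gre] G. Greaves, *Power-free values of binary forms*, Quart. J. Math. 43 (1992).

[HB1] D. R. Heath-Brown, *The density of rational points on curves and surfaces*, Ann. of Math. 155 (2002).

[HB2] D. R. Heath-Brown, *Counting rational points on algebraic varieties*, Lecture Notes in Math. 1891 (2006).

[HB3] D. R. Heath-Brown, *Power-free values of polynomials*, Quart. J. Math. 64 (2013); arXiv:1103.2028.

[He1] H. A. Helfgott, *Power-free values, large deviations, and integer points on irrational curves*, J. Théor. Nombres Bordeaux 19 (2007); arXiv:math/0411369.

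[He2] H. A. Helfgott, *Square-free values of f(p), f cubic*, Acta Math. 213 (2014).

[Ho1] C. Hooley, *On the power free values of polynomials*, Mathematika 14 (1967).

[Ho2] C. Hooley, *On the power-free values of polynomials in two variables*, in Analytic Number Theory, Cambridge Univ. Press (2009).

[KPS] T. Krick, L. M. Pardo and M. Sombra, *Sharp estimates for the arithmetic Nullstellensatz*, Duke Math. J. 109 (2001).

[Na] M. Nair, *Power free values of polynomials*, Mathematika 23 (1976).

[OA] OpenAI, *Squarefree values of quartics and power-free values of polynomials*, preprint, 24 September 2026, github.com/openai/math.

[Ph] P. Philippon, *Sur des hauteurs alternatives III*, J. Math. Pures Appl. 74 (1995).

[Re] T. Reuss, *Power-free values of polynomials*, Bull. London Math. Soc. 47 (2015); arXiv:1307.2802.

[Sa] P. Salberger, *Counting rational points on projective varieties*, Proc. London Math. Soc. 126 (2023).

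[Xi] S. Y. Xiao, *Power-free values of binary forms and the global determinant method*, IMRN (2017); arXiv:1505.05587.
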